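\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{question}{Question}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{{\bf E}}
\newcommand{\prob}{{\bf P}}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}

\title{Optimal gradient decay for harmonic functions on amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $v_n(h)$ be the $2^n$-th largest value of the gradient of a function $h$ on a Cayley graph. For every regular sequence $\psi$ with $\sum\psi(n)=\infty$ we construct an amenable group with a bounded nonconstant harmonic function satisfying $v_n(h)\leq\psi(n)$, and we prove that no amenable group has a nonconstant harmonic function with $\sum v_n(h)<\infty$. This locates the exact threshold for the decay of gradients of harmonic functions on amenable groups.
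\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G$ be a group with identity $e$ and a finite symmetric generating set $S$. We write $|x|$ for word length and $B_r=\{x:|x|\leq r\}$. A function $h:G\to\R$ is {\it harmonic} if $Ph=h$, where
\[
Ph(x)=\frac1{|S|}\sum_{s\in S}h(xs).
\]
The Cayley graph is {\it Liouville} if all its bounded harmonic functions are constant. The {\it gradient} of $h$ at $x$ is measured by
\[
|\nabla h|(x)=\max_{s\in S}|h(xs)-h(x)|.
\]
Throughout, $X_n=s_1\cdots s_n$ is simple random walk, with the $s_i$ independent and uniform on $S$.

On a nonabelian free group, the probability that the walk ends up in a given half-tree is a harmonic function of the starting point, and its gradient decays exponentially. On $\Z^d$, a harmonic function whose gradient tends to zero is constant. We study how much of the first kind of behavior is compatible with amenability.

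Cheeger and Gromov \cite{CG} showed that on an amenable group a harmonic function with gradient in $\ell^2$ is constant. Gromov \cite[\S 8.A]{Gr} asked whether the reduced $\ell^p$-cohomology of an amenable group vanishes for all $1<p<\infty$. By work of Gournay (see \cite{Go} and \cite[Theorem 2]{AGK}), the degree one case amounts to excluding nonconstant harmonic functions with gradient in any $\ell^p$. This was done for several classes, including polycyclic groups \cite{Te} and Liouville groups \cite{Go}. The general case is listed as open in \cite{AGK}. A related theorem of Karlsson \cite{Ka} concerns decay with distance. It says that if the edges at distance $n$ from $e$ are given regular summable lengths $\psi(n)$, and the resulting Floyd boundary has at least three points, then $G$ has a nonabelian free subgroup.

Gournay asked whether the gradient of a nonconstant harmonic function on an amenable group can tend to zero at all. Amir, Gerasimova and Kozma \cite{AGK} recently showed that it can, on $\Z_2\wr\Z^5$ and also on a Liouville group. Their basic estimate for the first example is logarithmic in the position of the lamplighter. This leaves the problem of finding which rates of decay are possible.

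To measure decay without specifying where the large gradients lie, we define
\[
v_n(h)=\inf\Big\{\sup_{x\notin A}|\nabla h|(x)\ :\ A\subset G,\ |A|<2^n\Big\},\qquad n\geq0.
\]
The gradient tends to zero exactly when $v_n(h)\to0$. It lies in some $\ell^p$ with $p<\infty$ exactly when $v_n(h)$ decays exponentially. We call a sequence $\psi(0),\psi(1),\ldots$ {\it regular} if it is positive and nonincreasing and $\psi(n+1)/\psi(n)\to1$. The answer to the problem is as follows.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item For every regular $\psi$ with $\sum\psi(n)=\infty$ there are an elementary amenable group $G$, a Cayley graph of $G$ of degree three, and a nonconstant harmonic function $h:G\to[0,1]$ such that
\[
|\nabla h|(x)\leq\psi(|x|)\quad\mbox{for all }x,\qquad v_n(h)\leq\psi(n)\quad\mbox{for all }n.
\]
\item On any Cayley graph of a finitely generated amenable group, every nonconstant harmonic function satisfies $\sum v_n(h)=\infty$.
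\end{enumerate}
\end{thm}

For example, the $m$-th largest gradient can be $O(1/(\log m\log\log m))$, but it cannot be $O(1/(\log m(\log\log m)^{1+\eps}))$ for any $\eps>0$. Balls grow at most exponentially, so summability of $\psi$ is also the exact threshold for bounds of the form $|\nabla h|(x)\leq\psi(|x|)$. The degree one case of Gromov's question is the special case of part 2 in which $v_n(h)$ decays exponentially.

\medskip
\noindent{\bf Remark.} The sum $\sum v_n(h)$ is equivalent to the Macaev norm of the gradient. A connection between this norm and the entropy of random walks was found by Voiculescu \cite{Vo}.

\section{Construction}\label{sec:construct}

In this section we prove part 1 of Theorem \ref{thm:main}. Fix a regular $\psi$ with $\sum\psi(n)=\infty$. Regularity implies that for every $\lambda>1$ there is $C_\lambda$ such that
\begin{equation}\label{eq:regular}
\psi(i)\leq C_\lambda\lambda^{|i-j|}\psi(j)\qquad\mbox{for all }i,j\geq0.
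\end{equation}

Our group is a direct limit of virtually free groups, of the kind used by Olshanskii, Osin and Sapir \cite{OOS} to obtain a lacunary hyperbolic amenable group. We carry a harmonic function along the sequence. Each stage has three steps:
\begin{enumerate}
\item Pass to a quotient in which one more subgroup is finite.
\item Inside finitely many cosets of that subgroup, bring the function down to zero with slope $\eps\psi$. This is where we use $\sum\psi(n)=\infty$.
\item Restore harmonicity. The correction is small because the walk leaves those cosets quickly, however large they are.
\end{enumerate}

All groups in this section are quotients of $\Gamma_0=\langle a,t\mid a^2\rangle$, with $S=\{a,t,t^{-1}\}$. In such a group $\Gamma$ we put
\[
a_i=t^iat^{-i},\qquad F_j(\Gamma)=\langle a_0,\ldots,a_j\rangle,\qquad F_{-1}(\Gamma)=\{e\}.
\]

\begin{defn}
The group $\Gamma$ has {\bf level $k$} if
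\begin{enumerate}
\item it has a presentation on $a,t$ whose relators are words in $a_0,\ldots,a_k$,
\item $F_k(\Gamma)$ is finite, and
\item $\Gamma$ is not amenable.
\end{enumerate}
\end{defn}

In particular $\Gamma_0$ has level $0$. The standard facts about HNN extensions that we use can be found in \cite[Chapter IV]{LS} and \cite{Se}.

\begin{lemma}\label{lem:quotient}
Let $\Gamma$ have level $k$. There are $\rho\in(0,1)$ and $D<\infty$ such that for every $L$ the group $\Gamma$ has a quotient $\Gamma'$ of level $k+1$ with the following properties. Here $K'=F_{k+1}(\Gamma')$.
\begin{enumerate}
\item[(a)] The quotient map is injective on $B_{L+1}$.
\item[(b)] $\prob(xX_n\in gK')\leq\rho^n$ for all $x,g\in\Gamma'$ and $n\geq0$.
\item[(c)] Call two distinct left cosets of $K'$ adjacent if an edge of the Cayley graph joins them. The resulting graph is a tree. Any two points of one coset that both have a neighbor in a given adjacent coset are at distance at most $D$.
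\end{enumerate}
\end{lemma}

\begin{proof}
For each $j\geq k$, the group $\Gamma$ is the HNN extension of $F_j=F_j(\Gamma)$ along the isomorphism $F_{j-1}\to tF_{j-1}t^{-1}$. Indeed, this extension maps to $\Gamma$, is generated by $a$ and $t$, and satisfies the defining relations of $\Gamma$. Taking $j=k$ shows that $\Gamma$ is virtually free, and hence residually finite. From now on we use the splitting with $j=k+1$, and write
\[
K=F_{k+1},\qquad F=F_k,\qquad F'=tFt^{-1}.
\]
Let $D$ be the largest length of an element of the finite set $F\cup F'$.

If $F=F'$ then $F$ is normal and $\Gamma$ is virtually cyclic, which is excluded. Since $|F|=|F'|$, both are therefore proper subgroups of $K$. We may thus fix $b\in K\setminus(F\cup F')$.

Let $M$ be a normal subgroup of finite index in $K$ that meets $F$ and $F'$ trivially, and let $\Gamma'$ be the quotient of $\Gamma$ by the normal closure of $M$. Then $\Gamma'$ is the HNN extension of the finite group $K'=K/M$ along $F\to F'$, and its relators are words in $a_0,\ldots,a_{k+1}$.

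Write each nontrivial element of $B_{2L+2}\subset\Gamma$ as a reduced word in the HNN extension of $K$. That these words are reduced and nontrivial is expressed by finitely many conditions of the form $u\notin F$, $u\notin F'$ or $u\neq e$, with $u\in K$. Since $F$ and $F'$ are finite, residual finiteness lets us choose $M$ so that all these conditions, and also $b\notin F\cup F'$, still hold in $K'$. Britton's lemma gives (a).

By Britton's lemma again, $t$ and $btb^{-1}$ freely generate a free subgroup of $\Gamma'$. In particular $\Gamma'$ has level $k+1$. By Kesten's theorem \cite{Ke} there is an absolute constant $c>0$ such that each unit vector $\phi\in\ell^2(\Gamma')$ is moved a distance at least $c$ by right translation by one of these two elements. Their lengths are at most $\ell=2|b|+1$, where $|b|$ is measured in $\Gamma$. Hence
\[
\langle(I-P)\phi,\phi\rangle=\frac16\sum_{s\in S}\|\phi(\cdot\,s)-\phi\|_2^2\geq\frac{c^2}{6\ell^2}.
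\]
As $P$ is symmetric and has nonnegative entries, $\|P\|\leq\rho$ for some $\rho\in(0,1)$ that does not depend on $M$. The function $P^n1_{gK'}$ is invariant under left multiplication by $gK'g^{-1}$, so
\[
|K'|\,\big(P^n1_{gK'}(x)\big)^2\leq\|P^n1_{gK'}\|_2^2\leq\rho^{2n}|K'|.
\]
This is (b).

An $a$-edge stays in one coset of $K'$, and the edge from $g$ to $gt$ joins $gK'$ to $gtK'$. The graph in (c) is therefore the Bass--Serre tree of the extension. The edges $(g,gt)$ and $(g',g't)$ lie over the same edge of this tree only if $g^{-1}g'\in F'$, and then $(gt)^{-1}(g't)\in F$. This proves (c).
\end{proof}

By (a) we may identify the balls of radius $L$ in $\Gamma$ and $\Gamma'$ as labelled graphs. Note that (b) implies $\prob(xX_n=g)\leq\rho^n$ in both groups.

\subsection{Transferring the function}

For a function $f$ and neighbors $x,y$ let $df(x,y)=f(y)-f(x)$. For a function $\omega$ on oriented edges let
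\[
\|\omega\|_\psi=\sup_{x,\ s\in S}\frac{|\omega(x,xs)|}{\psi(|x|)},\qquad
\dv\omega(x)=\frac13\sum_{s\in S}\omega(x,xs).
\]
If the group is not amenable and $\omega$ is finitely supported, we also define
\[
\mathcal H\omega=\omega+d\Big(\sum_{n\geq0}P^n\dv\omega\Big).
\]

\begin{defn}
A {\bf step function} is a function $f:\Gamma\to[0,1]$ such that $df$ is finitely supported. Its {\bf harmonic part} is
\[
\hat f=\lim_{n\to\infty}P^nf=f+\sum_{n\geq0}P^n(Pf-f).
\]
\end{defn}

On a nonamenable group the series converges geometrically. The function $\hat f$ is harmonic and takes values in $[0,1]$, and $d\hat f=\mathcal H\,df$. Moreover $d\hat f$ decays exponentially, as in (\ref{eq:expdecay}) below, so $\|d\hat f\|_\psi<\infty$.

\begin{lemma}\label{lem:transfer}
Let $\Gamma$ have level $k$, let $f$ be a step function on $\Gamma$, and let $\gamma>0$. For all large $L$ there is a step function $f'$ on the group $\Gamma'$ of Lemma \ref{lem:quotient} such that
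\[
\|d\widehat{f'}\|_\psi\leq\|d\hat f\|_\psi+\gamma
\qquad\mbox{and}\qquad
|d\widehat{f'}(e,a)-d\hat f(e,a)|\leq\gamma.
\]
\end{lemma}

\begin{proof}
Let $\eps>0$. The constants $C$ below may depend on $\Gamma$, $f$ and $\psi$, but not on $\eps$ or $L$. Choose $r$ so that $|\nabla f|$ vanishes outside $B_r$. Put $r_0=r+D+1$ and
\[
\varphi(n)=\max\Big\{0,\ 1-\eps\sum_{r_0\leq j<n}\psi(j)\Big\}.
\]
Since $\sum\psi(j)=\infty$, there is $r_1$ such that $\varphi(n)=0$ for $n\geq r_1$. We take $L>r_1+2D+2$. Then $f$ is defined on $B_L\subset\Gamma'$, and we regard $df$ as a function on the edges of $\Gamma'$ supported in $B_r$.

Let $W$ be the union of the cosets of $K'$ that meet $B_{r_0}$. There are at most $2^{r_0+2}$ of them, and they form a subtree of the tree in (c). A {\it branch} is the union of the cosets in one component of the complement of this subtree. Its {\it gate} is the set of its points that have a neighbor in $W$. By (c), no edge joins two different branches, and each gate is nonempty and has diameter at most $D$.

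Let $\pi$ be the identity on $W$, and let it send each branch to one point of its gate. Define
\[
f'(x)=f(\pi x)\,\varphi(|\pi x|),
\]
which is understood to be zero when $|\pi x|\geq r_1$. We claim that $f'$ is a step function and that
\begin{equation}\label{eq:omega}
df'=df+\omega,\qquad\|\omega\|_\psi\leq C\eps,
\end{equation}
where $\omega$ vanishes on all edges that have no endpoint in $W$.

On such edges $df'=df=0$. So let $xy$ be an edge with an endpoint in $W$. Then $\pi$ moves each of $x$ and $y$ by at most $D$. If $|x|>r_1+D+1$ then again $df'(x,y)=df(x,y)=0$.

Otherwise the $D$-neighborhood of $\{x,y\}$ lies in $B_L$. We have $f(\pi x)=f(x)$, because if $x\notin W$ then $|x|>r_0$ and a geodesic from $x$ to $\pi x$ avoids $B_r$. The same holds for $y$, and so
\[
df'(x,y)=f(y)\varphi(|\pi y|)-f(x)\varphi(|\pi x|).
\]
If $f(x)\neq f(y)$ then $x,y\in B_r$ and this equals $df(x,y)$. If $f(x)=f(y)$, its absolute value is at most
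\[
(2D+1)\,\eps\,\psi\big(\max\{0,|x|-D-1\}\big)\leq C\eps\psi(|x|).
\]
This proves the claim.

We now estimate the two terms of $d\widehat{f'}=\mathcal H\,df+\mathcal H\omega$. The function $\dv\omega$ is supported on $W$ and its neighbors. By (b), the probability that $xX_n$ lies in this set is at most
\[
\prob(xX_n\in W)+3\prob(xX_{n+1}\in W)\leq C\rho^n.
\]
Using (\ref{eq:omega}), and (\ref{eq:regular}) with $\lambda=\rho^{-1/2}$, we get
\[
|P^n\dv\omega(x)|\leq C\eps\rho^{n/2}\psi(|x|).
\]
Summing over $n$ gives
\begin{equation}\label{eq:error}
\|\mathcal H\omega\|_\psi\leq C\eps.
\end{equation}

Next let $u=\dv df$, which is supported in $B_r$. In both $\Gamma$ and $\Gamma'$ we have $|P^nu(x)|\leq C\rho^n$, and $P^nu(x)=0$ for $n<|x|-r$. So in both groups
\begin{equation}\label{eq:expdecay}
|\mathcal H\,df(x,xs)|\leq C\rho^{|x|}.
\end{equation}
By (\ref{eq:regular}) there is $r_2$, independent of $L$, such that the right side is at most $\eps\psi(|x|)$ when $|x|>r_2$. For $|x|\leq r_2+1$ and $n\leq L-r_2-1$, the value $P^nu(x)$ is the same in the two groups. Hence for large $L$ the two versions of $\mathcal H\,df(x,xs)$ differ by at most $\eps\psi(|x|)$ for all $x\in B_{r_2}$. The version in $\Gamma$ is $d\hat f(x,xs)$. Together with (\ref{eq:error}), this gives both assertions once $\eps$ is small enough.
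\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{thm:main}]
The Cayley graph of $\Gamma_0$ is the $3$-regular tree. Let $f_0$ be the indicator of the reduced words that begin with $a$. Then $\hat f_0(e)=1/3$ and $\hat f_0(a)=2/3$.

Given $(\Gamma_k,f_k)$, apply Lemma \ref{lem:transfer} with $\gamma=2^{-k}/12$ and $L\geq k$ to obtain $(\Gamma_{k+1},f_{k+1})$. For every $k$ we then have
\[
\|d\hat f_k\|_\psi\leq\|d\hat f_0\|_\psi+\frac16,\qquad \hat f_k(a)-\hat f_k(e)\geq\frac16.
\]
Let $G$ be the direct limit of the groups $\Gamma_k$. The map $\Gamma_k\to G$ is injective on $B_{k+1}$. A subsequence of the $\hat f_k$ therefore converges pointwise to a function $h:G\to[0,1]$. This function is harmonic and nonconstant, and $\|dh\|_\psi<\infty$. After multiplying $h$ by a small constant we have $|\nabla h|(x)\leq\psi(|x|)$.

Any finitely many of the $a_i$ lie in a conjugate of some $F_k(G)$, which is finite. Thus the $a_i$ generate a locally finite normal subgroup with cyclic quotient, and $G$ is elementary amenable.

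Finally, run the construction with $\psi(n+1)$ in place of $\psi(n)$. Then $v_n(h)\leq\psi(1)\leq\psi(n)$ for $n\leq1$. For $n\geq2$ we have $|B_{n-2}|<2^n$, and so again $v_n(h)\leq\psi(n)$.
\end{proof}

\section{Summable rates}\label{sec:summable}

Part 2 of Theorem \ref{thm:main} will come from the following criterion, in which the function need not be harmonic.

\begin{lemma}\label{lem:main}
Let $f:G\to\R$ satisfy $\sum v_n(f)<\infty$. If $f(X_n)$ converges almost surely to a nonconstant real random variable, then $G$ is not amenable.
\end{lemma}

The idea is that the value $f(X_i^{-1}X_j)$ retains information about the steps taken just after time $i$. The current position thus carries an amount of information that is linear in time, and its distribution is exponentially spread out. This in turn keeps $X_i^{-1}X_j$ away from the large gradients of $f$, so that the information is preserved. We will show that these two effects sustain each other even when the walk is conditioned to return regularly to a F\o lner set. That is impossible, since the set is finite.

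In subsection \ref{subsec:limit} we check that harmonic functions satisfy the convergence hypothesis. In subsection \ref{subsec:good} we describe the paths along which information is preserved, and in subsection \ref{subsec:last} we count them.

When a function $f$ with $v_n=v_n(f)\to0$ is fixed, we write
\begin{equation}\label{eq:An}
A_n=\{x:|\nabla f|(x)>v_n\}.
\end{equation}
These sets increase with $n$, and $|A_n|<2^n$.

\subsection{Limits along the walk}\label{subsec:limit}

Let $H_N$ be the entropy of $X_N$, in natural logarithms, and let
\[
O_N(A)=\sum_{j=0}^{N-1}\prob(X_j\in A).
\]
We recall two facts from \cite{KV}. The mutual information of $X_1$ and $X_N$ equals $H_N-H_{N-1}$ and is nonincreasing in $N$, so it is at most $H_N/N$. Also, the Cayley graph is Liouville if and only if $\lim H_N/N=0$.

\begin{lemma}\label{lem:occupation}
There is $C$, depending only on $|S|$, such that $H_N\,O_N(A)\leq CnN$ whenever $n,N\geq1$ and $|A|<2^n$.
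\end{lemma}

\begin{proof}
Put $r=n+1$. Give cost $1$ to each element of $S$ and cost $r$ to each element of $A\cup A^{-1}$. Let $\|g\|$ be the least total cost of a product equal to $g$. Coding the elements of $A\cup A^{-1}$ by binary strings of length $r$, we see that at most $(|S|+2)^m$ elements have $\|g\|=m$. Consequently
\[
H_N\leq C(\E\|X_N\|+1).
\]

For $i\geq0$ let $\tau_i$ be the first $j$ with $\|X_j\|=i(2r+1)$. Each step changes $\|X_j\|$ by at most one, so at least $(\|X_N\|+1)/(2r+1)$ of the $\tau_i$ are at most $N$. The sets $X_{\tau_i}A$ are disjoint, since $\|\cdot\|$ is within $r$ of $i(2r+1)$ on the $i$-th of them. We count the visits to these sets before time $2N$. By the strong Markov property,
\[
2N\geq O_N(A)\sum_{i\geq0}\prob(\tau_i\leq N)\geq O_N(A)\,\frac{\E\|X_N\|+1}{2r+1}.
\]
The two displays give the lemma.
\end{proof}

The next proof uses the entropy method of Erschler and Karlsson \cite{EK} and of Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}.

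\begin{lemma}\label{lem:limit}
Let $h$ be harmonic, with $|\nabla h|(e)>0$ and $\sum v_n(h)^2<\infty$. Then the Cayley graph is not Liouville, and $h(X_N)$ converges almost surely to a nonconstant real random variable.
\end{lemma}

\begin{proof}
By the maximum principle $G$ is infinite. We may assume that $h(e)=0$. Put $V_N=\E h(X_N)^2$, so that $V_1>0$. With $v_n$ and $A_n$ defined for $h$, we have
\[
|\nabla h|^2\leq\sum_{n\geq0}(v_n^2-v_{n+1}^2)1_{A_{n+1}}.
\]
Since $h(X_N)$ is a martingale, it follows that
\begin{equation}\label{eq:upper}
\frac{H_N}{N}V_N\leq\sum_{n\geq0}(v_n^2-v_{n+1}^2)\frac{H_N}{N}O_N(A_{n+1}).
\end{equation}
By Lemma \ref{lem:occupation} the $n$-th term is at most $C(n+1)(v_n^2-v_{n+1}^2)$. These bounds add up to $C\sum v_n^2<\infty$.

For a lower bound, let $\alpha$ be the law of $(X_1,X_N)$ and let $\beta$ be the product of its marginals. The function $\phi(x,y)=h(x)h(y)$ has mean $V_1$ under $\alpha$ and mean zero under $\beta$. Its second moment is at most $v_0^2V_N$ under both. By Cauchy--Schwarz,
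\begin{equation}\label{eq:lower}
V_1^2\leq\sum\phi^2(\sqrt\alpha+\sqrt\beta)^2\cdot\sum(\sqrt\alpha-\sqrt\beta)^2\leq4v_0^2V_N\frac{H_N}{N}.
\end{equation}
Here we bounded $\sum(\sqrt\alpha-\sqrt\beta)^2$ by the relative entropy of $\alpha$ with respect to $\beta$, which is the mutual information.

Suppose that $H_N/N\to0$. We claim that $H_NO_N(A)/N\to0$ for every finite $A$. This is clear if the walk is transient. If it is recurrent, Doeblin's ratio limit theorem \cite[\S I.9]{Ch} gives $O_N(A)/O_N(A')\to|A|/|A'|$ for every finite nonempty $A'$. Applying Lemma \ref{lem:occupation} to a set $A'$ of size $2^n-1$, we get
\[
\limsup_{N\to\infty}\frac{H_N}{N}O_N(A)\leq\frac{Cn|A|}{2^n-1}
\]
for every $n\geq1$, and the claim follows. By dominated convergence the right side of (\ref{eq:upper}) now tends to zero, which contradicts (\ref{eq:lower}).

Hence $\lim H_N/N>0$, and (\ref{eq:upper}) shows that $V_N$ is bounded. The martingale converges almost surely and in $L^2$, and its limit has variance at least $V_1$.
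\end{proof}

\subsection{Good words}\label{subsec:good}

From now on $f$ is as in Lemma \ref{lem:main}, and $\xi=\lim f(X_n)$. Choose $c_1<c_2$ and $\delta>0$ so that $\prob(\xi<c_1)$ and $\prob(\xi>c_2)$ both exceed $2\delta$. Put $\eta=(c_2-c_1)/4$. We fix an integer $R$ so large that
\begin{equation}\label{eq:spread}
\prob\big(|f(X_R)-c|>2\eta\big)\geq2\delta\qquad\mbox{for every }c\in\R
\end{equation}
and
\begin{equation}\label{eq:settled}
\prob\Big(\sup_{j\geq R}|f(X_j)-f(X_R)|>\eta\Big)\leq10^{-4}\delta.
\end{equation}
For an integer $Q$ put
\[
T=QR,\qquad J=\lfloor\delta^2Q\rfloor,\qquad\theta=\exp(-2\delta^2Q).
\]
We fix $Q$ so large that $J\geq1$ and
\begin{equation}\label{eq:choiceQ}
T\sum_{l\geq1}v_{Jl}\leq\eta,\qquad QT\theta^{1/2}\leq10^{-6}.
\end{equation}
The first inequality is our only use of summability. It can be arranged because $T/J$ stays bounded as $Q\to\infty$, while
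\[
J\sum_{l\geq1}v_{Jl}\leq Jv_J+\sum_{n>J}v_n\longrightarrow0.
\]

A {\it block} is a sequence of $T$ elements of $S$. An {\it $m$-word} is a sequence $(s_1,\ldots,s_{mT})$, viewed as $m$ consecutive blocks. Probabilities refer to uniformly chosen words. We write $X_{i,j}=s_{i+1}\cdots s_j$, and call $X_{0,mT}$ the {\it product} of the word. The {\it checkpoints} are the $Q$ times $0,R,\ldots,(Q-1)R$ in its first block.

\begin{defn}
An element $y\in G$ {\bf fits} a block if
\[
|f(X_{0,i}^{-1}y)-f(X_{i,i+R})|\leq2\eta
\]
for all but at most $\delta Q$ checkpoints $i$.
\end{defn}

\begin{defn}
An $m$-word with $m\in\{1,2\}$ is a {\bf defect} if more than $\delta Q$ checkpoints $i$ satisfy
\[
\max_{i+R\leq j\leq mT}|f(X_{i,j})-f(X_{i,i+R})|>\eta.
\]
An $m$-word with $m\geq3$ is a {\bf defect} if
\[
X_{i,j}\in A_{J(m-2)}
\]
for some checkpoint $i$ and some $j$ with $(m-1)T\leq j<mT$. A word is {\bf good} if no run of consecutive blocks in it is a defect.
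\end{defn}

Every run of consecutive blocks in a good word is again good. We need three facts about good words.

\begin{lemma}\label{lem:fits}
The product of a nonempty good word fits its first block.
\end{lemma}

\begin{proof}
Let the word have $m$ blocks. If $m\leq2$, the assertion holds because the word is not a defect.

Suppose that $m\geq3$. The first two blocks do not form a defect, so
\[
|f(X_{i,2T})-f(X_{i,i+R})|\leq\eta
\]
for all but at most $\delta Q$ checkpoints $i$. For $3\leq l\leq m$ the first $l$ blocks do not form a defect either. By (\ref{eq:An}), $|\nabla f|(X_{i,j})\leq v_{J(l-2)}$ for every checkpoint $i$ and all $(l-1)T\leq j<lT$. Therefore (\ref{eq:choiceQ}) gives
\[
|f(X_{i,mT})-f(X_{i,2T})|\leq T\sum_{l\geq1}v_{Jl}\leq\eta.
\]
Since $X_{i,mT}=X_{0,i}^{-1}X_{0,mT}$, the product fits the first block.
\end{proof}

\begin{lemma}\label{lem:spread}
For every $y\in G$, the probability that an $m$-word is good and has product $y$ is at most $\theta^m$.
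\end{lemma}

\begin{proof}
First fix $z\in G$, and reveal one block $R$ letters at a time. At checkpoint $i$ the number $f(X_{0,i}^{-1}z)$ is known, and $X_{i,i+R}$ is independent of what has been revealed. By (\ref{eq:spread}), the number of checkpoints with
\[
|f(X_{0,i}^{-1}z)-f(X_{i,i+R})|>2\eta
\]
stochastically dominates a binomial variable with parameters $Q$ and $2\delta$. By Hoeffding's inequality, $z$ fits the block with probability at most $\theta$.

Now suppose that an $m$-word is good and has product $y$. Applying Lemma \ref{lem:fits} to its final segments, we see that $X_{0,lT}^{-1}y$ fits block number $l+1$ for each $0\leq l<m$. Given the first $l$ blocks, this has probability at most $\theta$. Multiplying these bounds proves the lemma.
\end{proof}

\begin{lemma}\label{lem:defect}
Let $q_m$ be the probability that an $m$-word is a defect and that its first $m-1$ blocks form a good word. Then $q_m\leq100^{-m}$ for all $m\geq1$.
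\end{lemma}

\begin{proof}
For $m\leq2$ we have $q_m\leq10^{-4}$, by (\ref{eq:settled}) and Markov's inequality.

For $m\geq3$, condition on the first and last blocks. For a checkpoint $i$ and $(m-1)T\leq j<mT$ we have
\[
X_{i,j}=X_{i,T}\;X_{T,(m-1)T}\;X_{(m-1)T,j},
\]
and the two outer factors are known. So on the event in question, the middle $m-2$ blocks form a good word whose product lies in a known set of size at most $QT2^{J(m-2)}$. Since $2^J\leq\theta^{-1/2}$, Lemma \ref{lem:spread} and (\ref{eq:choiceQ}) give
\[
q_m\leq QT\theta^{(m-2)/2}\leq10^{-6(m-2)}\leq100^{-m}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}\label{subsec:last}

Amenability enters through the following form of the F\o lner condition.

\begin{lemma}\label{lem:folner}
If $G$ is amenable, there is a finite set $U$ containing $e$ such that $\prob(xX_T\in U)\geq1/4$ for every $x\in U$.
\end{lemma}

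\begin{proof}
Let $p(x,y)=\prob(xX_T=y)$, which is symmetric in $x$ and $y$. By F\o lner's criterion some finite set $U$ satisfies
\[
\sum_{x,y\in U}p(x,y)>\frac{|U|}2.
\]
Take a smallest such set. It is not empty. Deleting a point $x$ lowers the right side by $1/2$ and the left side by at most $2\prob(xX_T\in U)$. By minimality, this last quantity exceeds $1/2$. A left translate of $U$ contains $e$.
\end{proof}

We now count good words by an induction familiar from pattern avoidance, in the form used by Rosenfeld \cite{Ro}.

\begin{proof}[Proof of Lemma \ref{lem:main}]
Suppose that $G$ is amenable, and take $U$ from Lemma \ref{lem:folner}. Let $E_n$ be the event that the first $n$ blocks of the walk form a good word and that $X_{lT}\in U$ for $0\leq l\leq n$. Put $Z_n=\prob(E_n)$, so that $Z_0=1$.

The event $E_n\cap\{X_{(n+1)T}\in U\}$ has probability at least $Z_n/4$. If it occurs and $E_{n+1}$ does not, then for some $1\leq m\leq n+1$ the last $m$ of the first $n+1$ blocks form a defect. The first $m-1$ blocks of this defect form a good word, and $E_{n+1-m}$ occurs. The event $E_{n+1-m}$ is independent of those $m$ blocks. Hence
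\begin{equation}\label{eq:count}
Z_{n+1}\geq\frac{Z_n}4-\sum_{m=1}^{n+1}q_mZ_{n+1-m}.
\end{equation}

We show by induction that $Z_{n+1}\geq Z_n/8$. If this holds for all smaller indices, then $Z_{n+1-m}\leq8^{m-1}Z_n$. By (\ref{eq:count}) and Lemma \ref{lem:defect},
\[
Z_{n+1}\geq Z_n\Big(\frac14-\sum_{m\geq1}\frac{8^{m-1}}{100^m}\Big)=Z_n\Big(\frac14-\frac1{92}\Big)\geq\frac{Z_n}8.
\]
Thus $Z_n\geq8^{-n}$ for all $n$. But Lemma \ref{lem:spread} gives $Z_n\leq|U|\theta^n$, and $\theta<1/8$ by (\ref{eq:choiceQ}). For large $n$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{thm:main}]
Let $h$ be a nonconstant harmonic function with $\sum v_n(h)<\infty$. Left translation preserves harmonicity and the numbers $v_n(h)$, so we may assume that $|\nabla h|(e)>0$. Since $\sum v_n(h)^2<\infty$, Lemma \ref{lem:limit} shows that $h(X_n)$ converges almost surely to a nonconstant limit. By Lemma \ref{lem:main}, $G$ is not amenable.
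\end{proof}

\section{An open problem}\label{sec:open}

The functions of Section \ref{sec:construct} are bounded, so the Cayley graphs built there are not Liouville. For Liouville graphs the threshold must be different. By Lemma \ref{lem:limit}, a nonconstant harmonic function on a Liouville Cayley graph satisfies $\sum v_n(h)^2=\infty$, while the second example of \cite{AGK} shows that $v_n(h)$ can tend to zero. We have not determined whether the exponent $2$ is the right one.

\begin{question}
Given $p>2$, does some Liouville Cayley graph carry a nonconstant harmonic function $h$ with $\sum v_n(h)^p<\infty$?
\end{question}

\end{document}
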